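\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\bm}{\mathbf m}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{Sums of twelve ascending powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the equation
$$n=x_1^2+x_2^3+\cdots+x_{12}^{13}$$
has a solution in positive integers for every large $n$. Earlier results required thirteen summands. The last exponent may be replaced by any integer from $13$ to $19$.
\end{abstract}

\maketitle

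\section{Introduction}

Roth \cite{Roth} asked how many terms are needed for the equation
\begin{equation}\label{rep}
n=x_1^2+x_2^3+\cdots+x_s^{s+1}
\end{equation}
to be soluble in positive integers for all large $n$, and he showed that $s=50$ is enough. Work of Thanigasalam \cite{Th}, Vaughan \cite{V71}, Br\"udern \cite{Br} and Ford \cite{Ford} brought this number down to $14$, and Liu and Zhao \cite{LZ} reached $s=13$. Recently Mermet \cite{Me} showed that, with thirteen variables, the last exponent can be raised from $14$ to $17$.

We remove the thirteenth variable altogether.

\begin{theorem}\label{thm1}
Every sufficiently large integer $n$ has a representation
$$n=x_1^2+x_2^3+\cdots+x_{12}^{13}$$
in positive integers $x_1,\ldots,x_{12}$.
\end{theorem}

This is the case $\ell=13$ of the following result.

\begin{theorem}\label{thm2}
Let $13\le \ell\le 19$, and put $\sigma=\frac12+\frac13+\cdots+\frac1{12}+\frac1\ell$. There is a constant $B$ such that, for all large $n$, the equation
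\begin{equation}\label{main}
n=x_1^2+x_2^3+\cdots+x_{11}^{12}+x_{12}^{\ell}
\end{equation}
has $\gg n^{\sigma-1}(\log n)^{-B}$ solutions in positive integers.
\end{theorem}

On taking $x_{13}=1$, one sees that in the thirteen-variable problem the last exponent can now be arbitrary. It is expected that $s=3$ suffices in \eqref{rep}, while square-root cancellation in the circle method would give $s=10$. We do not obtain $s=11$. Our criterion is that the second sum in \eqref{criterion} should exceed $3/2$, and without the last variable our estimates give only about $1.47$.

The proof rests on two ingredients, both concerning moments of smooth Weyl sums. The first, in Section 3, is to arrange the terms of a Weyl sum in a matrix, according to their residues to two moduli. Averaging over a fibre of the map $\alpha\mapsto p^k\alpha$ turns such a matrix into another of the same kind. This gives an induction in which no off-diagonal terms have to be counted. Matrix-valued moments are familiar from the theory of non-commutative $\Lambda(p)$-sets \cite{Ha}, although we use no result of that theory.

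The second ingredient, in Section 4, is a form of the efficient differencing of Vaughan \cite{V89} and Wooley \cite{W92} which is carried out on each level set of the Weyl sum separately. The moduli can then depend on the level, and this makes the mean square of the differenced sums, used by Vaughan and Wooley \cite{VW}, much more effective. Fractional moments, which entered the iterative method in \cite{W95}, cause no extra difficulty, because a colouring of residue classes removes the singular solutions. The use of level sets and fibres, and the treatment of terms not coprime to the modulus, are taken from Chow and Dietmann \cite{CD}; see also Davidson \cite{Da}.

From Liu and Zhao \cite{LZ} we take the Weyl sums over products of primes, and the idea of rescaling their moments on wide major arcs, which was developed further in \cite{BW}. No diminishing ranges and no published tables of exponents are needed.

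We write $e(z)=e^{2\pi iz}$, and $\varepsilon$ is an arbitrarily small positive number. Integrals without limits are taken over $\mathbb R/\mathbb Z$.

\section{Outline of the proof}

Let $R$ be large, let $\cP$ be the set of primes in $(R/2,R]$, and put $\Pi=|\cP|\asymp R/\log R$. We use the same letter for a tuple $x\in\cP^r$ and for the product of its entries, and $\E$ denotes the uniform average over tuples. For $k\ge3$ and $r\ge0$ let
$$g_r(\alpha)=g_{k,r}(\alpha)=\E_{x\in\cP^r}\,e(\alpha x^k),\qquad P=R^r .$$
Then $|g_r|\le1$, and
\begin{equation}\label{descent}
g_r(\alpha)=\E_{m\in\cP^j}\,g_{r-j}(m^k\alpha)\qquad(0\le j\le r).
\end{equation}
The integer $r$ is arbitrary but fixed, and constants implied by $\ll$ and $O$ may depend on $r$, $k$ and $\varepsilon$. We write $X\lesssim Y$ if for each $\varepsilon>0$ there is a number $C$, \emph{independent of $r$}, such that $X\ll R^CP^\varepsilon Y$.

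A pair $(s,\delta)$ of real numbers with $s\ge1$ and $0\le\delta<s$ is called \emph{permissible} for $k$ if
$$\int|g_r(\alpha)|^{2s}\,d\alpha\lesssim P^{\delta-s}.$$
To such a pair we always attach the number $a=(s-\delta)/k$, with the same subscript if there is one. Parseval's identity shows that $(1,0)$ is permissible. By H\"older's inequality, a permissible pair remains so if $s$ is decreased and $\delta$ is increased. Since $|g_r|\le 1$, it also remains so if $s$ is increased and $a$ is decreased.

Fix $\ell$ with $13\le\ell\le19$, and put $\cK=\{3,4,\ldots,12,\ell\}$. Sections 3--5 are devoted to the following lemma.

\begin{lemma}\label{lemexp}
For each $k\in\cK$ there is a permissible pair $(s_k,\delta_k)$ with $2s_k\ge k+1$, such that
\begin{equation}\label{criterion}
\sum_{k\in\cK}\frac1{s_k}\le2\qquad\text{and}\qquad\sum_{k\in\cK}\frac{a_k}{s_k}>1.5008 .
\end{equation}
\end{lemma}

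Let $\rho$ be a sufficiently large fixed integer divisible by every $k\in\cK$. For the application we take
$$R=(n/20)^{1/\rho},\qquad f_k(\alpha)=g_{k,\rho/k}(\alpha),\qquad H(\alpha)=\prod_{k\in\cK}f_k(\alpha).$$
The frequencies of $H$ lie in $[1,11n/20]$. Fix a smooth function $W:\mathbb R\to[0,1]$ which is supported in $[1/4,2]$ and equals $1$ on $[2/5,3/2]$, and put
$$F(\alpha)=\sum_{x\ge1}2xW(x^2/n)e(\alpha x^2),\qquad \mathcal N(n)=\int F(\alpha)H(\alpha)e(-n\alpha)\,d\alpha .$$
Then $\mathcal N(n)$ counts solutions of \eqref{main} with non-negative weights.

Let $\fM(Q)$ be the union of the arcs $|q\alpha-b|\le Q/n$ with $q\le Q$ and $(b,q)=1$. Put $Q_0=n^{1/100}$, and let $\fN\supseteq\fM(Q_0)$ be the union of the disjoint arcs $|\alpha-b/q|\le Q_0/n$ with $q\le Q_0$ and $(b,q)=1$. The next two lemmas are proved in Sections 6 and 7.

\begin{lemma}\label{lemminor}
The integral of $|FH|$ over the complement of $\fM(Q_0)$ is $o(1)$.
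\end{lemma}

\begin{lemma}\label{lemmajor}
There is a function $\mathfrak S(n)\gg1$ such that
$$\int_{\fN}F(\alpha)H(\alpha)e(-n\alpha)\,d\alpha=\mathfrak S(n)+o(1).$$
\end{lemma}

\section{Mean values of matrix-valued Weyl sums}

For a matrix-valued function $M(\alpha)$ and $p\ge1$ we write
$$\|M\|_p=\Big(\int\tr\,(M^*M)^{p/2}\,d\alpha\Big)^{1/p}.$$
These norms satisfy the triangle and H\"older inequalities. We also need the Araki--Lieb--Thirring inequality \cite{Ar}: if $X,Y$ are positive semidefinite and $\gamma\ge1$, then
\begin{equation}\label{ALT}
\tr\,(Y^{1/2}XY^{1/2})^\gamma\le\tr(X^\gamma Y^\gamma).
\end{equation}

\begin{lemma}\label{lemmatrix}
If $k\ge4$, then $(k/2,0)$ is permissible for $k$.
\end{lemma}

\begin{proof}
Put $s=k/2$. In this proof only, $\ll$ may conceal a fixed power of $\log R$.

Let $u,v$ be coprime squarefree products of $i$ and $j$ primes of $\cP$ respectively, where $|i-j|\le1$, and put $h=i+j$. Implied constants may depend on $h$. Let $E(y)$ be the $u^k\times v^k$ matrix with entry $1$ in position $(y\bmod u^k,\ y\bmod v^k)$ and $0$ elsewhere, and define
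$$M_r(\alpha;u,v)=\Pi^{-r}\sum_{\substack{x\in\cP^r\\(x,uv)=1}}e(\alpha x^k)E(x^k).$$
We claim that
\begin{equation}\label{claim}
\|M_r(\cdot\,;u,v)\|_{2s}^2\ll\tau(r,h),\qquad\text{where }\ \tau(r,h)=R^{3k-r-(s-1)\min(h,\,r/s)} .
\end{equation}
The case $u=v=1$ gives the lemma. Write $M=M_r(\cdot\,;u,v)$ and $\tau=\tau(r,h)$.

Suppose first that $h\ge r/s-2$. Then $u^k,v^k\gg PR^{-3k/2}$. The congruence $x^k\equiv y\pmod{u^k}$ has at most $k^i$ solutions coprime to $u$, and similarly for $v$. So each row and each column of $M$ receives $O(R^{3k/2})$ terms, and the operator norm of $M(\alpha)$ is $O(R^{3k/2}\Pi^{-r})$. Also $\|M\|_2^2\ll\Pi^{-r}$ by Parseval's identity. Hence $\|M\|_{2s}^2\ll R^{3k-2r+r/s}\le\tau$.

Now suppose that $h<r/s-2$. We use induction on $r$, and for fixed $r$ downward induction on $h$. By transposition we may assume that $j\le i$. In the present case
\begin{equation}\label{taus}
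\tau(r,h+1)=R^{1-s}\tau,\qquad \tau(r-l,h)\le R^{2l-1}\tau\quad(1\le l\le r).
\end{equation}
For $p\in\cP$ with $p\nmid uv$, put
$$K_{p,l}(\alpha)=\Pi^{l-r}\sum_{\substack{y\in\cP^{r-l}\\(y,uv)=1}}e\big(\alpha(p^ly)^k\big)E\big((p^ly)^k\big).$$
This is $M_{r-l}(p^{kl}\alpha;u,v)$ with its rows and columns permuted, so $\|K_{p,l}\|_{2s}^2\ll R^{2l-1}\tau$. Since $M=\Pi^{-1}\sum_pK_{p,1}$, there is a prime $p$ such that $K=K_{p,1}$ satisfies
$$\|M\|_{2s}^2=\|M^*M\|_s\le\|M^*K\|_s .$$
Let $A$ be the part of $M$ in which $p\nmid x$. By inclusion and exclusion,
$$A-M=\sum_{l=1}^r(-1)^l\binom rl\Pi^{-l}K_{p,l},$$
whence $\|A-M\|_{2s}^2\ll\tau/R$. As $\|K\|_{2s}^2\ll R\tau$, it follows that
\begin{equation}\label{MAK}
\|M\|_{2s}^2\ll\|A^*K\|_s+\tau .
\end{equation}

Put $X=AA^*$, $Y=KK^*$ and $\theta=s/(2s-2)\in(0,1]$. If $(x_\mu,\xi_\mu)$ and $(y_\nu,\eta_\nu)$ are the eigenvalues and orthonormal eigenvectors of $X$ and $Y$, then
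$$\tr(X^bY^c)=\sum_{\mu,\nu}x_\mu^by_\nu^c\,|\langle\xi_\mu,\eta_\nu\rangle|^2 .$$
Since $(xy)^{s/2}=(xy^{s-1})^\theta(x^s)^{1-\theta}$, inequality \eqref{ALT} and the ordinary H\"older inequality give
\begin{equation}\label{interp}
\|A^*K\|_s^s\le\int\tr(X^{s/2}Y^{s/2})\,d\alpha\le\Big(\int\tr(XY^{s-1})\,d\alpha\Big)^{\theta}\|A\|_{2s}^{2s(1-\theta)} .
\end{equation}
The function $Y$ has period $p^{-k}$. In the last integral we may therefore replace $X(\alpha)$ by the average of $X(\alpha+b/p^k)$ over $b\bmod p^k$. The entries of $X$ are sums over pairs $x,x'$ coprime to $uvp$ with $x^k\equiv x'^k\pmod{v^k}$, and the averaging adds the condition $x^k\equiv x'^k\pmod{p^k}$. Thus the average is $\widetilde M\widetilde M^*$, where $\widetilde M=M_r(\cdot\,;u,vp)$. By \eqref{taus} and the induction hypothesis,
$$\int\tr(XY^{s-1})\,d\alpha\le\|\widetilde M\|_{2s}^2\|K\|_{2s}^{2s-2}\ll R^{1-s}\tau\,(R\tau)^{s-1}=\tau^s .$$
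Now \eqref{MAK} and \eqref{interp} yield
$$\|M\|_{2s}^2\ll\tau^\theta\big(\|M\|_{2s}^2+\tau\big)^{1-\theta}+\tau,$$
and \eqref{claim} follows.
\end{proof}

\section{Efficient differencing on level sets}

Call $\alpha$ \emph{regular} if
$$\Pi^{-i}|g_{r-i}(d^k\alpha)|\le\frac{|g_r(\alpha)|}{2(r+1)^r}\qquad\text{for all }1\le i\le r\text{ and }d\in\cP^i .$$
Suppose that $m$ is a product of at most $r$ primes of $\cP$, and let $g^{(m)}$ be the part of $g_r$ in which $(x,m)=1$. Expanding $\prod_{i\le r}(1-1_{p_i\mid m})$ shows that $g^{(m)}-g_r$ is a sum of fewer than $(r+1)^r$ terms $\pm\Pi^{-i}g_{r-i}(d^k\alpha)$. Hence
\begin{equation}\label{coprime}
|g^{(m)}(\alpha)|\ge\tfrac12|g_r(\alpha)|\qquad\text{for regular }\alpha .
\end{equation}
For $0\le t\le1$ put
$$V=P^{(t-1)/2},\qquad S_t=\{\alpha\text{ regular}:\ V\le|g_r(\alpha)|\le2V\}.$$
All estimates below are uniform in $t$.

\begin{lemma}\label{lemlevel}
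Let $s>1$ and $0\le\delta<s$. If $\meas S_t\lesssim P^{\delta-st}$ for $0\le t\le1$, then $(s,\delta)$ is permissible.
\end{lemma}

\begin{proof}
Let $I_r=\int|g_r|^{2s}d\alpha$. The points with $|g_r|<P^{-1/2}$ contribute at most $P^{-s}$. The remaining regular points are covered by $O(\log P)$ sets $S_t$. At an irregular point, $|g_r(\alpha)|^{2s}\ll\sum_{i,d}\Pi^{-2si}|g_{r-i}(d^k\alpha)|^{2s}$. Thus, for some $C$ independent of $r$,
$$I_r\ll R^CP^{\delta-s+\varepsilon}+\sum_{i=1}^r\Pi^{(1-2s)i}I_{r-i}.$$
Since $2s-1>s-\delta$, induction on $r$ gives $I_r\ll R^CP^{\delta-s+\varepsilon}$ with the same $C$.
\end{proof}

We now set up the differencing. Let $1\le\nu<k$, and take real numbers
$$0=\Theta_0\le\Theta_1\le\cdots\le\Theta_\nu\qquad\text{with}\quad\Theta_i-\Theta_{i-1}\le1 .$$
Put $J_i=\lfloor r\Theta_i/k\rfloor$ and $N_i=P^{i-\Theta_i}$. Let $\bm=(m_1,\ldots,m_\nu)$ with $m_i\in\cP^{J_i-J_{i-1}}$, and write
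$$m=m_1\cdots m_\nu,\qquad q_i=m_i^k,\qquad L_i=q_1\cdots q_i .$$
Then $L_i\gtrsim P^{\Theta_i}$. Let $\cW_i=\cW_i(\bm)$ be the set of integer tuples $\bw\in[1,P]^i$ such that $L_j\mid w_1\cdots w_j$ for every $j\le i$. For such $\bw$ put $u_\bw=w_1\cdots w_i/L_i$. The divisor bound gives
\begin{equation}\label{sizeW}
|\cW_i|\lesssim N_i .
\end{equation}
Define polynomials with integer coefficients by
$$\psi_\emptyset(z)=z^k,\qquad\psi_{\bw,w}(z)=\frac{\psi_\bw(z+w)-\psi_\bw(z)}w .$$
For $\bw\in\cW_i$, the polynomial $\psi_\bw$ has degree $k-i$ and leading coefficient $k!/(k-i)!$. By a \emph{sum of order $i$} attached to $\bm$ and $\bw$ we mean
$$G_\bw(\beta)=\sum_{1\le z\le P}c(z)\,e\big(\beta u_\bw\psi_\bw(z)\big),$$
where $c(z)\ll1$, and $c(z)=0$ unless all the derivatives $\psi_\bw^{(l)}(z)$ with $1\le l\le k-i$ are coprime to $m$. The coefficients may depend on $\bm$ and $\bw$, but their bound may not. In particular, $\Pi^rg^{(m)}$ is a sum of order $0$.

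\begin{lemma}\label{lemstep}
Let $G_\bw$ be a sum of order $i<\nu$, and put $q=q_{i+1}$. There are sums $G_{\bw,w}$ of order $i+1$, one for each $w$ with $(\bw,w)\in\cW_{i+1}$, such that for all real $\beta$,
$$\frac1q\sum_{b\bmod q}\Big|G_\bw\Big(\frac{\beta+b}q\Big)\Big|^2\le O(P)+\operatorname{Re}\sum_wG_{\bw,w}(\beta).$$
\end{lemma}

\begin{proof}
Write $\psi=\psi_\bw$ and $u=u_\bw$. For each prime $p\mid m$, join two distinct residues modulo $p$ if one of the polynomials $\psi^{(l)}$, $0\le l<k-i$, takes the same value at both. These polynomials are not constant modulo $p$, so the graph has degree at most $k^2$ and can be properly coloured with $k^2+1$ colours. Colour an integer $z$ by the list of its colours for all $p\mid m$. This uses $O(1)$ colours.

Suppose that $c(z)\ne0$, that $w\ge 1$, and that $z$ and $z+w$ have the same colour. We claim that
\begin{equation}\label{nonsing}
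\big(\psi_{\bw,w}^{(l)}(z),\,m\big)=1\qquad(0\le l<k-i).
\end{equation}
Indeed, let $p\mid m$. If $p\nmid w$, then the colouring gives $\psi^{(l)}(z+w)\not\equiv\psi^{(l)}(z)\pmod p$. If $p\mid w$, then $\psi_{\bw,w}^{(l)}(z)\equiv\psi^{(l+1)}(z)\not\equiv0\pmod p$.

By orthogonality, the left side in the lemma equals
$$\sum_{y\bmod q}\Big|\sum_{u\psi(z)\equiv y\ (\mathrm{mod}\ q)}c(z)e\big(\beta u\psi(z)/q\big)\Big|^2 .$$
Split the inner sum by colour, apply Cauchy's inequality, and expand. The diagonal contributes $O(P)$. The other terms come in conjugate pairs, from integers $z$ and $z+w$ of the same colour with $q\mid uw\,\psi_{\bw,w}(z)$. By \eqref{nonsing} with $l=0$, this condition is equivalent to $q\mid uw$, that is, to $(\bw,w)\in\cW_{i+1}$. The phase is $\beta u_{\bw,w}\psi_{\bw,w}(z)$, and the other cases of \eqref{nonsing} give the required support condition.
\end{proof}

We next estimate the mean square of the differenced sums, under the assumption that
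\begin{equation}\label{range}
\nu=1,\ k\ge3,\qquad\text{or}\qquad\nu=2,\ k\ge4,\qquad\text{or}\qquad\nu=3,\ k\ge7 .
\end{equation}
We use the theorem of Bombieri and Pila \cite{BP} that an absolutely irreducible plane curve of degree $d\ge2$ has $O_{d,\varepsilon}(P^{1/d+\varepsilon})$ integer points in a square of side $P$.

\begin{lemma}\label{lemsquare}
Assume \eqref{range}. For any sums $G_\bw$ of order $\nu$,
$$\int\Big|\E_\bm\sum_{\bw\in\cW_\nu(\bm)}G_\bw(\beta)\Big|^2d\beta\lesssim N_\nu P^{1-\Theta_\nu/k}.$$
\end{lemma}

\begin{proof}
The number of tuples $\bm$ is $M=\Pi^{J_\nu}$. It satisfies $M\gtrsim P^{\Theta_\nu/k}$ and $M\le P^{\nu/k}\le P^{1/2}$. The integral is $\ll M^{-2}$ times the number of solutions of
$$u_\bw\psi_\bw(z)=u_{\bw'}\psi_{\bw'}(z')$$
in $(\bm,\bw,z)$ and $(\bm',\bw',z')$. The common value is a positive multiple of $u_\bw$. By Cauchy's inequality and the divisor bound, we may therefore impose $u_\bw=u_{\bw'}=u$ at the cost of a factor $P^\varepsilon$. There are $\lesssim N_\nu$ values of $u$. For each of them there are $\lesssim M$ pairs $(\bm,\bw)$, and $\bw$ determines $\bm$ in $O(1)$ ways. It suffices to show that, for fixed $u$, there are $\lesssim MP$ solutions of
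\begin{equation}\label{curve}
\psi_\bw(z)=\psi_{\bw'}(z').
\end{equation}

If the curve \eqref{curve} contains no line defined over $\mathbb Q$, it has $O(P^{1/2+\varepsilon})$ integer points in $[1,P]^2$. Such pairs $\bw,\bw'$ contribute $\lesssim M^2P^{1/2}\le MP$.

Suppose that it does contain such a line. With $d=k-\nu$ and $y=z+\frac12\sum w_j$, we have
\begin{align*}
\frac{d!}{k!}\psi_\bw(z)&=\int_{[-1/2,1/2]^\nu}\Big(y+\sum w_j\xi_j\Big)^dd\boldsymbol\xi\\
&=y^d+\binom d2\mu_2y^{d-2}+\binom d4\mu_4y^{d-4}+\cdots,
\end{align*}
where $\mu_2=\frac1{12}\sum w_j^2$ and $\mu_4=3\mu_2^2-\frac1{120}\sum w_j^4$. Comparing the two leading terms shows that the line is $y'=\lambda y$, with $\lambda=\pm1$ and $\lambda^d=1$. As $d\ge2$, it follows that $\sum w_j^2=\sum w_j'^2$. When $\nu=3$ we have $d\ge4$, and so also $\sum w_j^4=\sum w_j'^4$.

Given $\bw'$, these equations leave $O(P^\varepsilon)$ choices for $\bw$. This is clear for $\nu\le2$. For $\nu=3$ they determine $U^2+UU'+U'^2$, where $U=w_1^2-w_2^2$ and $U'=w_2^2-w_3^2$, and then $U$, $U'$ and $\sum w_j^2$ determine $\bw$. Each curve has $O(P)$ points, so these pairs also contribute $\lesssim MP$.
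\end{proof}

\begin{lemma}\label{lemchain}
Let $0\le t\le1$ and $D\in\mathbb R$. Suppose that $(s_i,\delta_i)$, $1\le i\le\nu$, are taken from a fixed finite list of permissible pairs, and that
\begin{equation}\label{hyp}
s_it-\delta_i-a_i\Theta_i+2\Theta_{i-1}-i+1\ge D\qquad(1\le i\le\nu).
\end{equation}
Suppose also that either
\begin{enumerate}
\item[(a)] $\Theta_\nu-\Theta_{\nu-1}=1$, or
\item[(b)] \eqref{range} holds and $D\le(1+1/k)\Theta_\nu$.
\end{enumerate}
Then $\meas S_t\lesssim P^{-t-D}$.
\end{lemma}

\begin{proof}
Let $\phi_0$ be the indicator function of $S_t$. For $1\le i\le\nu$, let $\phi_i(\beta)$ equal $2^iV^{-1}|g_{r-J_i}(\beta)|$ when this is at least $1$, and $0$ otherwise. Put $D_i=D-2\Theta_{i-1}+i-1$. Then \eqref{hyp} gives
\begin{equation}\label{phi}
\int\phi_i\le\int\phi_i^2\le\int\phi_i^{2s_i}\lesssim V^{-2s_i}P^{(\delta_i-s_i)(1-\Theta_i/k)}\le P^{-D_i}.
\end{equation}
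If $\phi_{i-1}(\beta)>0$, then \eqref{descent} shows that
\begin{equation}\label{dominate}
\E_{m_i}\phi_i(q_i\beta)\ge2\phi_{i-1}(\beta)-1\ge\phi_{i-1}(\beta).
\end{equation}

Starting from a point $\beta$ with $\phi_i(\beta)>0$, choose $m_{i+1}$ at random, with probability proportional to $\phi_{i+1}(q_{i+1}\beta)$. Starting from $q_{i+1}\beta$, choose $m_{i+2}$ in the same way, and continue up to $m_\nu$. Write $\E_{i,\beta}$ for the resulting expectation; for $i=\nu$ there is nothing to average. By \eqref{dominate}, every non-negative function $\Phi$ of $\bm$ satisfies
\begin{equation}\label{chain}
\phi_{i-1}(\beta)\,\E_{i-1,\beta}\Phi\le\E_{m_i}\big(\phi_i(q_i\beta)\,\E_{i,q_i\beta}\Phi\big).
\end{equation}

For each $\bm$, begin with $G_\emptyset=\Pi^rg^{(m)}$ and construct sums $G_\bw$ of orders $1,\ldots,\nu$ by Lemma \ref{lemstep}. Put
\begin{align*}
U_i&=\E_{m_1,\ldots,m_i}\int\phi_i(\beta)\,\E_{i,\beta}\sum_{\bw\in\cW_i}|G_\bw(\beta)|^2\,d\beta,\\
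Z_i&=\E_{m_1,\ldots,m_i}\int\phi_i(\beta)\,\E_{i,\beta}\sum_{\bw\in\cW_i}G_\bw(\beta)\,d\beta .
\end{align*}
Apply \eqref{chain} to $U_{i-1}$ and take $q_i\beta$ as the new variable of integration. Lemma \ref{lemstep}, \eqref{sizeW} and \eqref{phi} give
\begin{equation}\label{UZ}
U_{i-1}\lesssim P^{1-D_i}N_{i-1}+|Z_i| .
\end{equation}

We show by downward induction on $i$ that $|Z_i|\lesssim P^{1-D_i}N_{i-1}$. In case (a) we have $N_\nu=N_{\nu-1}$, and the trivial bound $|Z_\nu|\lesssim P^{1-D_\nu}N_\nu$ suffices. In case (b), Schwarz's inequality, \eqref{phi} and Lemma \ref{lemsquare} give
$$|Z_\nu|^2\lesssim P^{-D_\nu}N_\nu P^{1-\Theta_\nu/k}=\big(P^{1-D_\nu}N_{\nu-1}\big)^2P^{D-(1+1/k)\Theta_\nu},$$
which also suffices. For $i<\nu$, Schwarz's inequality, \eqref{UZ} and the induction hypothesis give
$$|Z_i|^2\lesssim P^{-D_i}N_iU_i\lesssim P^{1-D_i-D_{i+1}}N_i^2=\big(P^{1-D_i}N_{i-1}\big)^2 .$$
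This completes the induction, and so $U_0\lesssim P^{1-D}$. On the other hand, \eqref{coprime} shows that
$$U_0\ge\tfrac14\Pi^{2r}V^2\meas S_t\gtrsim P^{1+t}\meas S_t .$$
The lemma follows.
\end{proof}

We deduce two rules for producing permissible pairs. The first is where the dependence of the moduli on the level is used. The second is Wooley's recursion \cite{W92}, here for real $s$.

\begin{lemma}\label{ruleA}
Assume \eqref{range}, and let $(s_1,\delta_1),\ldots,(s_\nu,\delta_\nu)$ be permissible for $k$. Put
$$y_\nu=1,\qquad y_i=\frac{2y_{i+1}}{a_i}\quad(1\le i<\nu),\qquad Y=\frac{ka_\nu}{k+1}+\sum_{i=1}^\nu y_i,$$
and
$$s=1+\frac1Y\sum_{i=1}^\nu y_is_i,\qquad\delta=\frac1Y\sum_{i=1}^\nu y_i(\delta_i+i-1).$$
If $\delta<s$, then $(s,\delta)$ is permissible for $k$.
\end{lemma}

\begin{proof}
Fix $t$ and put $D=(s-1)t-\delta$. By Lemma \ref{lemlevel}, it is enough to show that $\meas S_t\lesssim P^{-t-D}$. If $D\le0$ this follows from Parseval's identity, so let $D>0$.

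The function $\gamma(\Theta)=\max_j(s_jt-\delta_j-a_j\Theta)$ is continuous and decreases to $-\infty$. Put $\Theta_0=0$. For $1\le i\le\nu$, let $\Theta_i$ be the least number $\ge\Theta_{i-1}$ such that
\begin{equation}\label{greedy}
\gamma(\Theta_i)+2\Theta_{i-1}-i+1\le D .
\end{equation}
Replace $\gamma(\Theta_i)$ by its lower bound $s_it-\delta_i-a_i\Theta_i$, multiply by $y_i$, and sum over $i$. The terms in $\Theta_1,\ldots,\Theta_{\nu-1}$ cancel, and we obtain
$$YD-a_\nu\Theta_\nu\le D\sum_iy_i,\qquad\text{that is,}\qquad\Theta_\nu\ge\frac{kD}{k+1}.$$

Let $\mu\le\nu$ be the first index with $\Theta_\mu\ge\min\big(kD/(k+1),\,\Theta_{\mu-1}+1\big)$. Then $\Theta_\mu>\Theta_{\mu-1}$. Now $\Theta_i=\Theta_{i-1}$ implies $\Theta_{i+1}=\Theta_i$, so the sequence increases strictly up to the index $\mu$. Hence equality holds in \eqref{greedy} for $i\le\mu$. Decrease $\Theta_\mu$ to the above minimum. Lemma \ref{lemchain} now applies with $\mu$ in place of $\nu$, if at stage $i$ we use a pair that attains $\gamma(\Theta_i)$.
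\end{proof}

\begin{lemma}\label{ruleB}
Let $(s,\delta)$ be permissible for $k$, with $a\le1$, and let $1\le\nu<k$. Put
$$\theta=\frac1{2-a}+\frac{1-a}{2-a}\Big(\frac a2\Big)^{\nu-1}.$$
Then $(s+1,\delta+a\theta)$ is permissible for $k$.
\end{lemma}

\begin{proof}
Define $\theta_\nu=1$ and $\theta_i=(1+a\theta_{i+1})/2$, so that $\theta_1=\theta$. Take $\Theta_i=\theta_1+\cdots+\theta_i$, and use the pair $(s,\delta)$ at every stage. Then \eqref{hyp} holds with equality for $D=st-\delta-a\theta$. Apply Lemma \ref{lemchain}(a) and Lemma \ref{lemlevel}.
\end{proof}

\section{The proof of Lemma \ref{lemexp}}

By Lemma \ref{ruleA} with $\nu=1$, if $(s,0)$ is permissible then so is
$$\Big(1+\frac{s(k+1)}{s+k+1},\ 0\Big).$$
Starting from $s=1$, the iterates increase to the positive root $\kappa$ of $\kappa(\kappa-1)=k+1$. Since $|g_r|\le1$ and $\varepsilon$ is arbitrary, $(\kappa,0)$ is permissible. This and Lemma \ref{lemmatrix} give the following initial pairs $X_0$:
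$$(2.561,0),\quad(2.791,0),\quad(3,0),\quad(3.192,0)\qquad\text{for }k=3,4,5,6,$$
and $(k/2,0)$ for $k\ge7$.

Put $X_{-1}=X_{-2}=X_0$. For $4\le k\le7$ we obtain $X_{j+1}$ by applying Lemma \ref{ruleA} with $\nu=2$ to $X_j,X_{j-1}$, in this order. For $8\le k\le12$ we apply it with $\nu=3$ to $X_j,X_{j-1},X_{j-2}$. After each step, $s$ is rounded down and $\delta$ is rounded up to three decimal places, and the rounded values are used in later steps. The results are as follows.

{\small
$$\begin{array}{r|ccccc}
k&X_1&X_2&X_3&X_4&X_5\\ \hline
4&(3.438,0.227)\\
5&(3.689,0.207)&(4.109,0.365)\\
6&(3.912,0.192)&(4.377,0.346)&(4.757,0.493)&(5.046,0.623)\\
7&(4.218,0.184)&(4.695,0.334)&(5.091,0.479)&(5.398,0.609)&(5.638,0.725)\\
8&(4.917,0.280)&(5.565,0.513)&(6.168,0.760)&(6.716,1.011)\\
9&(5.405,0.280)&(6.048,0.510)&(6.649,0.753)&(7.199,0.999)\\
10&(5.894,0.280)&(6.531,0.507)&(7.129,0.746)&(7.678,0.988)&(8.174,1.227)\\
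11&(6.382,0.280)&(7.013,0.505)&(7.607,0.741)&(8.155,0.980)&(8.652,1.216)\\
12&(6.870,0.280)&(7.494,0.504)&(8.083,0.737)&(8.629,0.973)&(9.126,1.206)
\end{array}$$}

For $k=\ell$ we start from $(\ell/2,0)$ and use Lemma \ref{ruleB} with $\nu=12$. Each application increases $s$ by $1$ and replaces $a$ by $a+(1-a\theta)/\ell$. For $a\le0.7$ and $\ell\le19$, this is at least
$$a+\frac{2-2a}{19(2-a)}-10^{-6}.$$
Six applications, starting from $a=1/2$ and rounding down each time, give
$$a=0.5350,\quad0.5684,\quad0.6001,\quad0.6301,\quad0.6585,\quad0.6852 .$$
Since $\ell/2+6\le15.6$, we may take $s_\ell=15.6$ and $a_\ell=0.685$.

For $k=3$ we take $X_0$, and for $4\le k\le12$ we take the last pair in its row. In every case $2s_k\ge k+1$. In the next table, $1/s_k$ is rounded up and $a_k/s_k$ is rounded down.
$$\begin{array}{r|cc||r|cc}
k&1/s_k&a_k/s_k&k&1/s_k&a_k/s_k\\ \hline
3&0.39048&0.33333&9&0.13891&0.09569\\
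4&0.29087&0.23349&10&0.12234&0.08498\\
5&0.24337&0.18223&11&0.11559&0.07813\\
6&0.19818&0.14608&12&0.10958&0.07232\\
7&0.17737&0.12448&\ell&0.06411&0.04391\\
8&0.14890&0.10618&\text{sum}&1.99970&1.50082
\end{array}$$
This proves Lemma \ref{lemexp}.

\section{The minor arcs}

The following lemma is a version of the estimate in Section 5 of \cite{LZ}. We include a proof, since we need it for real $s$.

\begin{lemma}\label{lemscale}
Let $k\in\cK$, and let $(s,\delta)$ be permissible for $k$ with $2s\ge k+1$. For each $\varepsilon>0$ there is a number $C$, independent of $\rho$, such that
$$\int_{\fM(Q)}|f_k(\alpha)|^{2s}d\alpha\ll R^Cn^{\varepsilon-1}Q^{2-2a}\qquad(Q_0\le Q\le\sqrt n).$$
\end{lemma}

\begin{proof}
If $Q>\sqrt n/2$, the complete mean value suffices. Otherwise put $r=\rho/k$, and let $j$ be the largest integer with $R^{kj}\le n/(4Q^2)$. Then $0\le j\le r$.

Let $\alpha$ lie on the arc about $b/q$, and split the average \eqref{descent} according to the value of $d=(q,m^k)$. There are $O(1)$ values of $d$. If $d\mid m^k$, then $m$ is divisible by a fixed integer of size at least $d^{1/k}$, so the proportion of such $m\in\cP^j$ is $O(n^\varepsilon d^{-1/k})$. Since $2s-1\ge k$, H\"older's inequality gives
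\begin{equation}\label{gcd}
|f_k(\alpha)|^{2s}\ll n^\varepsilon\,\E_{m\in\cP^j}\frac{|g_{r-j}(m^k\alpha)|^{2s}}{(q,m^k)} .
\end{equation}

Now fix $m$ and one of the $O(1)$ divisors $d$ of $m^k$. If $(q,m^k)=d$, then $\alpha\mapsto m^k\alpha$ maps the arc about $b/q$ into the interval of radius $1/(4q'Q)$ about a reduced fraction $b'/q'$, where $q'=q/d$. Distinct intervals of this kind are disjoint modulo $1$. Moreover, $b'/q'$ determines $q$ and $b\bmod q'$, so each interval arises from at most $d$ arcs. This multiplicity cancels the denominator in \eqref{gcd}. As $m^k\gg R^{kj}$, we obtain
$$\int_{\fM(Q)}|f_k|^{2s}d\alpha\ll n^\varepsilon R^{-kj}\int|g_{r-j}|^{2s}d\alpha .$$
Finally, $R^{-kj}\ll R^kQ^2/n$ and $R^{k(r-j)}\gg Q^2$. The lemma follows from the definition of a permissible pair.
\end{proof}

Put
$$S(q,b)=\sum_{x=1}^qe(bx^2/q),\qquad v(\beta)=\int_{-\infty}^\infty W(y/n)e(\beta y)\,dy .$$
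For $(b,q)=1$ we have $S(q,b)\ll q^{1/2}$, and integration by parts gives $v(\beta)\ll n(1+n|\beta|)^{-5}$. Theorem 4.1 of \cite{V} states that
$$\sum_{x\le X}e\big((b/q+\beta)x^2\big)=\frac{S(q,b)}q\int_0^Xe(\beta y^2)\,dy+O\big(q^{1/2+\varepsilon}(1+X^2|\beta|)^{1/2}\big).$$
By partial summation, for $q\le\sqrt n$,
\begin{equation}\label{Fapprox}
F(b/q+\beta)=q^{-1}S(q,b)v(\beta)+O\big(n^{1/2+\varepsilon}(q+nq|\beta|)^{1/2}\big).
\end{equation}

\medskip
\noindent{\it Proof of Lemma \ref{lemminor}.}
By Dirichlet's theorem, $\fM(\sqrt n)$ is the whole circle. The complement of $\fM(Q_0)$ is therefore covered by $O(\log n)$ sets $\fM(Q)\setminus\fM(Q/2)$ with $Q_0\le Q\le\sqrt n$. On such a set $q+nq|\beta|\asymp Q$, and \eqref{Fapprox} gives $F(\alpha)\ll n^{1+\varepsilon}Q^{-1/2}$.

Apply H\"older's inequality to $H$ with the exponents $2s_k$ of Lemma \ref{lemexp}. The remaining weight $1-\sum1/(2s_k)\ge0$ is assigned to the constant function $1$, and $\meas\fM(Q)\ll Q^2/n$. Lemma \ref{lemscale} then gives
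$$\int_{\fM(Q)}|H(\alpha)|\,d\alpha\ll R^Cn^{\varepsilon-1}Q^{2-\sum a_k/s_k}.$$
By \eqref{criterion},
$$\int_{\fM(Q)\setminus\fM(Q/2)}|FH|\,d\alpha\ll R^Cn^{2\varepsilon}Q^{-0.0008}\le R^Cn^{2\varepsilon-8\cdot10^{-6}}.$$
Take $\varepsilon=10^{-6}$. Since $C$ does not depend on $\rho$, we can then fix $\rho$ so large that $R^C\le n^{\varepsilon}$. This proves the lemma. \qed

\section{Proof of Theorem \ref{thm2}}

It remains to treat $\fN$. In this section $C$ may depend on $\rho$.

\begin{lemma}\label{lemrational}
Let $k\in\cK$, $q\le Q_0$ and $(b,q)=1$. Then $f_k(b/q)\ll(\log n)^Cq^{\varepsilon-1/k}$.
\end{lemma}

\begin{proof}
We use the following consequence of Cauchy's inequality and orthogonality. If $(b',q')=1$, and $A_y,B_z$ are non-negative weights, each of total mass at most $1$, then
\begin{equation}\label{bilinear}
\Big|\sum_{y,z\bmod q'}A_yB_z\,e(b'yz/q')\Big|\le\big(q'\max_yA_y\max_zB_z\big)^{1/2}.
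\end{equation}

Put $r=\rho/k$. Classify the tuples in $\cP^r$ by the positions and values of those entries which divide $q$. There are $O(1)$ classes. Consider one with $i$ such entries, whose product is $d$. It carries the factor $\Pi^{-i}\ll(\log n)^C/d$, which is enough if $d^k\ge q$.

If $d^k<q$, then $i\le r/50$, and the other entries can be split into two groups, each of at least $r/3$ primes. Write $bd^k/q=b'/q'$ in lowest terms, so that $q'\ge q/d^k$. We have $R^{r/3}\ge(n/20)^{1/57}>q$, and a reduced residue modulo $q'$ has $O(q^\varepsilon)$ $k$th roots. Hence, for each group, the $k$th power of the product puts mass $\ll q^\varepsilon(\log n)^C/q'$ on each class modulo $q'$. By \eqref{bilinear}, the contribution is
$$\ll(\log n)^Cq^\varepsilon d^{-1}q'^{-1/2}\le(\log n)^Cq^{\varepsilon-1/k}. \qedhere$$
\end{proof}

\medskip
\noindent{\it Proof of Lemma \ref{lemmajor}.}
On $\fN$ we replace $F$ by the main term of \eqref{Fapprox}, with total error $O(n^{\varepsilon-1/2}Q_0^4)$. We then extend each integral over $\beta$ to the whole real line, with total error $O(Q_0^{-2})$. For every frequency $m$ of $H$, Fourier inversion gives
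$$\int_{-\infty}^\infty v(\beta)e\big((m-n)\beta\big)\,d\beta=W(1-m/n)=1 .$$
Thus the integral over $\fN$ is $\sum_{q\le Q_0}T(q)+o(1)$, where
$$T(q)=\frac1q\sum_{\substack{b\bmod q\\(b,q)=1}}S(q,b)H(b/q)e(-bn/q).$$
Since $\sum_{k\in\cK}1/k>1.65$, Lemma \ref{lemrational} gives $T(q)\ll(\log n)^Cq^{-1.1}$. So the terms with $q>L=(\log n)^{A}$ contribute $o(1)$, if $A$ is large enough.

Let $S_k^*(q,b)$ be the sum of $e(bx^k/q)$ over the reduced residues $x$ modulo $q$. For $q\le L$, the Siegel--Walfisz theorem gives
$$f_k(b/q)=\varphi(q)^{-1}S_k^*(q,b)+O(L^{-3}).$$
Hence $T(q)=T^*(q)+O(L^{-2})$, where
$$T^*(q)=\frac1{q\varphi(q)^{11}}\sum_{\substack{b\bmod q\\(b,q)=1}}S(q,b)e(-bn/q)\prod_{k\in\cK}S_k^*(q,b).$$
Applying \eqref{bilinear} to the $k$th powers of two independent reduced residues shows that $S_k^*(q,b)\ll q^{1/2+\varepsilon}$. Therefore $T^*(q)\ll q^{-4}$, and the integral over $\fN$ is $\mathfrak S(n)+o(1)$ with $\mathfrak S(n)=\sum_{q\ge1}T^*(q)$.

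The function $T^*$ is multiplicative, so $\mathfrak S(n)=\prod_p\chi_p$, where $\chi_p=1+O(p^{-4})$ uniformly in $n$. Moreover, $\chi_p$ is the limit as $h\to\infty$ of $\varphi(p^h)^{-11}$ times the number of solutions of
\begin{equation}\label{local}
x^2+\sum_{k\in\cK}u_k^k\equiv n\pmod{p^h},\qquad p\nmid\prod_{k\in\cK}u_k .
\end{equation}
This congruence is soluble for $h=1$. Indeed, if some $k\in\{3,5,7,11\}$ is coprime to $p-1$, then $u_k^k$ takes every non-zero value, and one may take $x\in\{0,1\}$. Otherwise $p>1155$, and the Cauchy--Davenport theorem applies because
$$\frac{p+1}2+\sum_{k\in\cK}\Big(\frac{p-1}k-1\Big)\ge p .$$
Hensel's lemma, applied to $u_3$ if $p\ne3$ and to $u_5$ if $p=3$, now gives at least $p^{11(h-1)}$ solutions of \eqref{local}. So $\chi_p\ge(p-1)^{-11}$ for every $p$, and $\mathfrak S(n)\gg1$. \qed

\medskip
\noindent{\it Proof of Theorem \ref{thm2}.}
Lemmas \ref{lemminor} and \ref{lemmajor} give $\mathcal N(n)\gg1$. Each solution of \eqref{main} is counted in $\mathcal N(n)$ with weight
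$$\ll n^{1/2}\prod_{k\in\cK}\Pi^{-\rho/k}\ll n^{1-\sigma}(\log n)^{B},$$
where $B=\sum_{k\in\cK}\rho/k$. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}. \qed

\end{document}
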